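\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}{Observation}

\newcommand{\dimh}{\dim_H}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The optimal bound for the Hausdorff dimension of the visible sets of planar
continua\footnote{2020 Mathematics Subject Classification: Primary 28A80. Secondary 28A78.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let \(\Gamma\subset\R^2\) be a compact connected set of Hausdorff dimension \(d\geq1\), and let
\[\Gamma_x=\{p\in\Gamma:[x,p]\cap\Gamma=\{p\}\}\]
be the part of it that is seen from \(x\). We prove that, for almost every \(x\),
\[\dimh(\Gamma_x)\leq\min\left\{\frac{1+d}{2},\ \frac32-\eps_0\right\},\]
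where \(\eps_0>0\) is absolute, and that the value \((1+d)/2\) is attained whenever \(d\leq7/5\).
In particular, the visibility conjecture is false for connected sets. For every \(d\), we identify
the best possible bound with the growth exponent of a finite packing problem.

We also extend O'Neil's estimate for the dimension of \(\{x:\dimh(\Gamma_x)>s\}\) to all
\(s>(1+d)/2\).
\end{abstract}

\section{Introduction}

The \emph{visible part} of a compact set \(\Gamma\subset\R^2\) from a point \(x\) is
\[\Gamma_x=\{p\in\Gamma:[x,p]\cap\Gamma=\{p\}\}.\]
We allow \(x\) to be a direction as well, in which case \([x,p]\) is the closed half-line that leaves
\(p\) in that direction. O'Neil~\cite{oneil} proved that if \(\Gamma\) is a continuum (a compact
connected set) of dimension \(d>1\), then
\begin{equation}\label{eq-oneil}
\dimh(\Gamma_x)\leq\tfrac12+\sqrt{d-\tfrac34}\quad\mbox{for almost every }x\in\R^2,
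\end{equation}
and asked for the correct upper bound.

The visibility conjecture (see, for instance, \cite[Conjecture~1.3]{ff}) predicted that the answer
is~\(1\), even without connectedness. This is so for quasicircles and for graphs of continuous
functions~\cite{jjmo}. For arbitrary compact sets and almost every direction, Orponen~\cite{orp1}
obtained the bound \(1.99\), D\c{a}browski~\cite{dab} obtained \(11/6\), and Orponen and
Rutar~\cite{or} recently obtained \(3/2\). The last bound is sharp~\cite{orp2}, so the conjecture
fails in general. The extremal set is far from connected, and whether the conjecture holds for
continua is Problem~1(a) of~\cite{orp2}. The question is repeated in~\cite{lt}, where Ahlfors
regular sets are studied. We prove the following.

\begin{thm}\label{thm-main}
There is an absolute constant \(\eps_0>0\) such that, if \(\Gamma\subset\R^2\) is a continuum with
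\(\dimh(\Gamma)=d\geq1\), then
\[\dimh(\Gamma_x)\leq\min\left\{\frac{1+d}{2},\ \frac32-\eps_0\right\}\]
for almost every point \(x\) and almost every direction \(x\).

For each \(d\in[1,\frac75]\) there is a continuum \(\Gamma\) of dimension \(d\) in the closed unit
disc such that \(\dimh(\Gamma_x)=(1+d)/2\) for almost every point \(x\) outside the disc and almost
every direction \(x\).
\end{thm}

The upper bound is smaller than both~\eqref{eq-oneil} and \(3/2\) for every \(d\in(1,2]\), and the
examples answer Problem~1(a) of~\cite{orp2} in the negative.

O'Neil deduced~\eqref{eq-oneil} from an estimate for the set of exceptional viewpoints, valid for
\(s>\frac12+\sqrt{d-3/4}\). We prove the same estimate in a larger range. By
Theorem~\ref{thm-main}, the new threshold cannot be lowered when \(d\leq7/5\).

\begin{thm}\label{thm-exc}
Let \(\Gamma\subset\R^2\) be a continuum with \(\dimh(\Gamma)=d>1\). If \((1+d)/2<s\leq d\), then
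\[\dimh\{x\in\R^2:\dimh(\Gamma_x)>s\}\leq\frac{d-s}{s-1}.\]
\end{thm}

Theorem~\ref{thm-main} is a consequence of a formula for the optimal bound that holds for all
\(d\). A \emph{flag} \(f=(u_f,t_f,v_f)\in\R^3\) consists of a base point \(\pi f=(u_f,t_f)\) and
the line
\[u=\ell_f(t)=u_f+v_f(t-t_f)\]
through it. We call \(t_f\) the \emph{height} of \(f\) and \(v_f\) its \emph{slope}. Write
\[f\prec g\quad\mbox{if}\quad\ell_f(\tau)<\ell_g(\tau)\mbox{ for }\tau=\max\{t_f,t_g\}.\]
For sets of flags, \(E\prec F\) means that \(f\prec g\) for all \(f\in E\) and \(g\in F\). The
\emph{box} with centre \(f\), \emph{shape} \((h,\phi)\) and \emph{width} \(w=h\phi\) is
\[B(f;h,\phi)=\{g:|t_g-t_f|\leq h,\ |v_g-v_f|\leq\phi,\ |u_g-\ell_f(t_g)|\leq h\phi\}.\]
Sets \(B_1,\ldots,B_N\) form a \emph{chain} if \(B_i\prec B_j\) whenever \(i<j\). Let
\(N(h,\phi)\) be the greatest length of a chain of boxes of shape \((h,\phi)\) contained in
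\(Q=[-1,1]^3\), and put
\[S(d)=\sup_{\substack{0<h,\phi\leq1\\ h\phi<1}}\min\left\{\frac{\log N(h,\phi)}{-\log(h\phi)},\
d-\frac{\log\phi}{\log(h\phi)}\right\}.\]

\begin{thm}\label{thm-S}
Let \(1\leq d\leq2\).
\begin{enumerate}
\item[(a)] If \(\Gamma\) is a continuum with \(\dimh(\Gamma)\leq d\), then
\(\dimh(\Gamma_x)\leq S(d)\) for almost every point and almost every direction \(x\).
\item[(b)] There is a continuum \(\Gamma\) in the closed unit disc with \(\dimh(\Gamma)\leq d\)
such that \(\dimh(\Gamma_x)=S(d)\) for almost every point \(x\) outside the disc and almost every
direction \(x\).
\item[(c)] \(S(d)\leq(1+d)/2\), with equality if \(d\leq7/5\).
\item[(d)] \(S(2)<3/2\).
\end{enumerate}
\end{thm}

Since \(S\) is non-decreasing, this gives Theorem~\ref{thm-main}. (When \(d\leq7/5\), the set
in~(b) has dimension exactly \(d\), by (a) and~(c).) We have not found a closed form for \(S(d)\)
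when \(d>7/5\). In particular, for the largest value \(S(2)\) we prove only that
\(6/5\leq S(2)<3/2\).

Two ideas in our upper bounds come from~\cite{oneil}: two lines of sight that cross bound a region
free of \(\Gamma\), and a typical visible point has other visible points well in front of it and
well behind it in a thin tube. Our boxes are the phase space rectangles of Cohen, Pohoata and
Zakharov~\cite{cpz}, from whom we also take the device of rescaling a box of nearly maximal
density. The greedy selection in Section~\ref{ssec-cover} is in the spirit of~\cite{wz}.
Self-affine families of point-line pairs were used for a different problem by Logunov and
Zakharov~\cite{lz}, and long chains are analogous to the vertical curves of dimension greater than
two that Antonelli and Young~\cite{ay} found in the Heisenberg group. The random perturbation of a
self-affine set follows Jordan, Pollicott and Simon~\cite{jps}, and our explicit chains are
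related to the classical sprouting constructions of Kakeya and Nikodym sets.

\section{Background and preliminary estimates}

We use Frostman's lemma, the mass distribution principle and the energy criterion for Hausdorff
dimension freely; see~\cite{mat}. The \(s\)-energy of a measure \(\mu\) is
\(I_s(\mu)=\iint|p-q|^{-s}\,d\mu(p)\,d\mu(q)\). A number is \emph{dyadic} if it is one of
\(1,\frac12,\frac14,\ldots\), and a shape is dyadic if both its entries are. Squares have sides
parallel to the axes. The letters \(C\) and \(c\) denote positive constants that may change from
line to line.

\subsection{Boxes and chains}

For \(B=B(f;h,\phi)\), write \(w(B)=h\phi\) and \(RB=B(f;Rh,R\phi)\). The affine map
\[A_B(u,t)=(u_f+v_fht+h\phi u,\ t_f+ht)\]
changes slopes by \(v\mapsto v_f+\phi v\). It therefore acts on flags, and it takes \(Q\) onto
\(B\). These maps form a group. The map \(A_B\) preserves \(\prec\), multiplies horizontal
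distances by \(h\phi\), and takes boxes of shape \((h',\phi')\) to boxes of shape
\((hh',\phi\phi')\). On the space of lines, with intercept and slope as coordinates, it has
Jacobian \(h\phi^2\). To \emph{normalise} \(B\) is to apply \(A_B^{-1}\).

\begin{lem}\label{lem-N}
For \(h,h',\phi,\phi'\in(0,1]\),
\[N(hh',\phi\phi')\geq N(h,\phi)N(h',\phi'),\qquad N(h,1)\geq\frac1{7h},\qquad
N(h,\phi)\leq\frac1{h\phi^2}.\]
Consequently \(1\leq S(d)\leq(1+d)/2\), and
\begin{equation}\label{eq-row}
N(\delta/\phi,\phi)\geq\frac{h\phi}{7\delta}\,N(h,\phi)\quad\mbox{for }0<\delta\leq h\phi.
\end{equation}
\end{lem}

\begin{proof}
For the first inequality, map one chain into each box of the other. For the second, use centres
\((u,0,0)\) with \(|u|\leq1-h\), spaced \(7h\) apart. The third holds because distinct members of
a chain have no line in common.

Taking \(\phi=1\) and \(h\to0\) gives \(S(d)\geq1\). If \(\phi=(h\phi)^\lambda\), then the two
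terms in the definition of \(S(d)\) are at most \(1+\lambda\) and \(d-\lambda\), so the smaller is
at most \((1+d)/2\). For~\eqref{eq-row}, take \((h',\phi')=(\delta/(h\phi),1)\).
\end{proof}

\subsection{A `three flags' estimate}

The \emph{ray} of a flag \(f\) is the open half-line \(\{(\ell_f(t),t):t>t_f\}\). If two rays of
different slopes meet at a point \(z\), their \emph{wedge} is the closed convex sector with vertex
\(z\) that is bounded by the parts of the rays above \(z\). Its \emph{aperture} is the difference
of the slopes. A set \(K\) of flags is \emph{admissible} if \(\pi K\) meets no ray of a flag in
\(K\) and no wedge formed by two such rays. This property passes to subsets and is preserved by
the maps \(A_B\). It is the only consequence of connectedness that we shall use.

Let \(K\subseteq Q\) be compact and admissible, and let \(0<\delta,\rho\leq1\). Put
\(H=100\delta/\rho\). We call \(f\in K\) \emph{\((\delta,\rho)\)-inner} if there are
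\(f^-,f^+\in K\) with
\[t_{f^-}<t_f-H,\qquad t_{f^+}>t_f+H,\qquad|\ell_{f^\pm}-\ell_f|\leq2\delta\mbox{ on }[-1,1].\]
The inner flags form a \(\sigma\)-compact set, which is empty unless \(\rho>100\delta\).

\begin{lem}\label{lem-three}
Among any three \((\delta,\rho)\)-inner flags based in a square of side \(\delta\), there are two
whose slopes differ by at most \(\rho\).
\end{lem}

\begin{proof}
Suppose not. If \(f\) is inner, then \(\pi f^+\) is within horizontal distance \(4\delta\) of the
ray of \(f^-\), and lies strictly to its left or strictly to its right. The side is the same for
two of the three flags, say \(f\) and \(g\), where \(v_g-v_f>\rho\).

Let \(t_0\) be the height of the centre of the square. For \(|t|\leq1\),
\[|\ell_{g^-}(t)-\ell_{f^-}(t)-(v_g-v_f)(t-t_0)|\leq6\delta.\]
The flags \(f^-,g^-\) are based below \(t_0-H/2\), and \(f^+,g^+\) are based above \(t_0+H/2\).
The function \(\ell_{g^-}-\ell_{f^-}\) is negative at \(t_0-H/2\) and exceeds \(44\delta\) on
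\([t_0+H/2,1]\). So the rays of \(f^-\) and \(g^-\) form a wedge. It contains \(\pi f^+\) if the
common side is the right, and \(\pi g^+\) if it is the left. This contradicts admissibility.
\end{proof}

\subsection{Rich boxes}

Fix \(\sigma>1\). For the rest of this section, all constants depend only on \(\sigma\). Given a
compact admissible set \(K\), we call a box \(B\) of shape \((h,\phi)\) \emph{rich} if \(K\cap B\)
carries a probability measure \(\kappa\) such that \(\kappa(B')\leq2^{-(i+j)\sigma}\) for all
integers \(i,j\geq0\) and all boxes \(B'\) of shape \((2^{-i}h,2^{-j}\phi)\). We first find, in
each rich box, a wedge that is hemmed in by points of \(\pi K\).

\begin{lem}\label{lem-gate}
There is \(c_0\in(0,1)\) with the following property. If \(Q\) is rich, then two flags of
\(K\cap Q\) form a wedge \(W\) of aperture at least \(c_0\), with vertex \(z\) say, and there are
\(p_1,p_2,p_3\in\pi(K\cap Q)\) such that:
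\begin{enumerate}
\item each of \(z,p_1,p_2,p_3\) is higher than its predecessor by at least \(c_0\);
\item \(p_1\) and \(p_3\) lie to the left of \(W\), and \(p_2\) lies to its right.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that \(K\subseteq Q\). Let \(\eta\) be dyadic. By using boxes of shapes \((\eta,1)\)
and \((1,\eta)\), we see that \(\kappa\) gives mass at most \(\eta^\sigma\) to the flags based in a
square of side \(\eta\), and also to the flags whose lines are within \(\eta\) of a given line on
\([-1,1]\).

For dyadic \(\eta<\rho\), let \(E\) be the set of \(f\in K\) such that no point of \(\pi K\) with
height in \([t_f+\eta,t_f+\rho]\) lies to the left of the ray of \(f\). We claim that
\begin{equation}\label{eq-record}
\kappa(E)\leq C\eta^{\sigma-1}/\rho.
\end{equation}
Divide \([-1,1]\) into \(2/\rho\) intervals of length \(\rho\). Fix one of them, and divide it into
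consecutive intervals \(I_k\) of length \(\eta\). Let \(E_k=\{f\in E:t_f\in I_k\}\). If
\(f\in E_k\), \(g\in E_l\) and \(l\geq k+2\), then \(u_g\geq\ell_f(t_g)\geq u_f-(t_g-t_f)\), that
is, \(u_g+t_g\geq u_f+t_f\). Hence the oscillations of \(u+t\) on the sets \(E_k\) have sum at
most \(8\), and \(\bigcup_k\pi E_k\) is covered by \(C/\eta\) squares of side \(\eta\). This
proves~\eqref{eq-record}. By symmetry, it also holds with `right' in place of `left'.

Put \(\rho_3=1\) and choose in turn \(\eta_3\), \(\rho_2=\eta_3/2\), \(\eta_2\),
\(\rho_1=\eta_2/2\) and \(\eta_1\), with each \(\eta_i<\rho_i\) so small that the bound
in~\eqref{eq-record} is at most \(1/6\). Then each flag \(f\) in a set of mass at least \(1/2\) has
points \(p_i\in\pi K\), with heights in \([t_f+\eta_i,t_f+\rho_i]\), that lie to the left, right
and left of its ray for \(i=1,2,3\). Let \(\eta=\eta_1/4\). For some \(\tau\), the set \(G\) of
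such flags with heights in \([\tau-\eta,\tau]\) has mass at least \(\eta/4\).

Map \(f\in G\) to \((\ell_f(\tau+\eta),\ell_f(\tau+2\eta))\in[-2,2]^2\), and divide \([-2,2]^2\)
into a grid of squares of dyadic side \(\eps\). Each square receives mass at most
\(C(\eps/\eta)^\sigma\), so at least \(c\eta^{1+\sigma}\eps^{-\sigma}\) squares are occupied. The
grid has fewer than \(8/\eps\) antidiagonals. As \(\sigma>1\), we can fix \(\eps\) so small that
some antidiagonal contains three occupied squares. This gives \(f,g\in G\) with
\[\ell_f(\tau+\eta)\geq\ell_g(\tau+\eta)+\eps,\qquad
\ell_f(\tau+2\eta)\leq\ell_g(\tau+2\eta)-\eps.\]
Their rays form a wedge of aperture at least \(2\eps/\eta\) whose vertex is below height
\(\tau+2\eta\). The points \(p_i\) associated with \(f\) have heights at least \(\tau+3\eta\). They
do not belong to the wedge, so they lie on the required sides of it.
\end{proof}

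We call \(p_1,p_2,p_3\) the \emph{posts}. Let \(f^*\) be the flag that is based \(c_0/2\) higher
than \(z\), whose line passes through \(z\), and whose slope is the mean of the slopes of the sides
of \(W\). The \emph{core} is the box \(B(f^*;c_0/4,c_0/4)\), which is contained in \(2Q\). The base
points and rays of its flags lie in \(W\), and the base points are between \(c_0/4\) and
\(3c_0/4\) higher than \(z\). By normalising, we fix for every rich box \(B\) a wedge \(W_B\),
three posts, and a core \(B^*\subseteq2B\).

Given \(R\geq1\), we call two boxes \(B,B'\) of the same shape \emph{close} if \(B\subseteq RB'\)
and \(B'\subseteq RB\).

\begin{prop}\label{prop-count}
There are \(R\geq1\) and \(c_1\in(0,1)\) with the following property. Let \(K\subseteq Q\) be
compact and admissible. For each dyadic shape, let \(n(h,\phi)\) be the greatest number of rich
boxes of shape \((h,\phi)\), no two of which are close. Then
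\begin{equation}\label{eq-count}
n(h,\phi)\leq N(c_1h,c_1\phi)
\end{equation}
and
\begin{equation}\label{eq-area}
\sum_{h,\phi}n(h,\phi)\,h^2\phi\leq C.
\end{equation}
\end{prop}

\begin{proof}
We begin with two observations.

\begin{obs}\label{obs-sep}
Suppose that \(p\in\pi K\) is higher than the vertices of the wedges \(W'\) and \(W\), and has
\(W'\) on its left and \(W\) on its right. Then \(W'\) lies strictly to the left of \(W\) at every
height, up to that of \(p\), at which both are present.
\end{obs}

Otherwise the right side of \(W'\) would cross the left side of \(W\) below \(p\), and the wedge
formed by these two rays would contain \(p\).

Now let \(B\) be rich, and let \(W'\) be a wedge whose vertex is below the posts of \(B\). No post
belongs to \(W'\). So either some post lies between \(W'\) and \(W_B\), or each post lies on the
same side of \(W'\) as of \(W_B\). In the second case, we say that \(W'\) \emph{threads} \(B\).

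\begin{obs}\label{obs-thread}
If \(W'\) threads \(B\) then, after normalising \(B\), both sides of \(W'\) have slope and
intercept bounded by \(C\).
\end{obs}

Indeed, if \(t_1<t_2<t_3\) are the heights of the posts, then each side \(\ell\) satisfies
\(\ell(t_1)>-1\), \(\ell(t_2)<1\) and \(\ell(t_3)>-1\), and the \(t_i\in[-1,1]\) are
\(c_0\)-separated.

Let \(B\) and \(B'\) be rich boxes of the same shape, with the vertex of \(W_{B'}\) no higher than
that of \(W_B\). Suppose that \(W_{B'}\) threads \(B\), and normalise \(B\). The wedge \(W_{B'}\)
has aperture at least \(c_0\) and has width at most \(C\) at height \(1\), so its vertex has
bounded height. By Observation~\ref{obs-thread}, the centre of the core of \(B'\) is then bounded,
and hence so is the centre of \(B'\). Thus \(B\) and \(B'\) are close, if \(R\) is large enough.
This fixes \(R\).

If \(B\) and \(B'\) are not close, it follows that a post of \(B\) lies between the two wedges.
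Both cores are based below this post. By Observation~\ref{obs-sep}, either \(B'^*\prec B^*\) or
\(B^*\prec B'^*\), according to the side on which \(W_{B'}\) lies.

Next, take three rich boxes of this shape, no two of them close, and suppose that
\(B'^*\prec B^*\prec B''^*\prec B'^*\). By cyclic symmetry, we may assume that \(W_B\) has the
highest vertex. One post of \(B\) has \(W_{B'}\) on its left and \(W_B\) on its right, and another
has \(W_B\) on its left and \(W_{B''}\) on its right. By Observation~\ref{obs-sep}, the lower of
these two posts has \(W_{B'}\) on its left and \(W_{B''}\) on its right. The same observation now
gives \(B'^*\prec B''^*\), a contradiction.

So the cores of a family counted by \(n(h,\phi)\) can be arranged in a chain. They lie in \(4Q\),
because each rich box meets \(Q\). Normalising \(4Q\) gives~\eqref{eq-count} with \(c_1=c_0/16\).

For~\eqref{eq-area}, choose an extremal family for each dyadic shape. The parallelograms
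\(\pi B^*\) have area \(ch^2\phi\) and lie in a fixed bounded set, so it is enough to show that
they have bounded overlap. Suppose that \(q\in\pi B^*\cap\pi B'^*\), where \(B\) and \(B'\) have
shapes \((h,\phi)\) and \((h',\phi')\). The point \(q\) belongs to both wedges and is below all six
posts. By Observation~\ref{obs-sep}, each wedge threads the other box. Now \(W_{B'}\) has aperture
at least \(c_0\phi'\), and its width at the height of \(q\) is at least \(c_0^2h'\phi'/4\).
Observation~\ref{obs-thread} gives \(\phi'\leq C\phi\) and \(h'\phi'\leq Ch\phi\), and the same
holds with the boxes interchanged. Hence only boundedly many shapes occur at \(q\). Each occurs at
most once, since distinct members of a chain have no base point in common.
\end{proof}

\subsection{A covering proposition}\label{ssec-cover}

\begin{prop}\label{prop-cover}
Let \(s>\sigma\), let \(K\subseteq Q\) be compact and admissible, and let \(\nu\) be a probability
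measure on \(K\) with
\begin{equation}\label{eq-frost}
\nu(B)\leq C_0\,w(B)^s\quad\mbox{for every box \(B\) of dyadic shape}.
\end{equation}
Let \(\delta\) be dyadic, and put \(\Delta=C_0\delta^{s-\sigma}\). Then there are a finite family
\(\mathcal B\) of boxes of dyadic shapes and widths at least \(\delta\), at most \(n(h,\phi)\) of
which have shape \((h,\phi)\), and disjoint Borel sets \(E_B\subseteq K\cap RB\) for
\(B\in\mathcal B\), such that
\[\Delta\,w(B)^\sigma\leq\nu(E_B)\leq C\Delta\,w(B)^\sigma\quad\mbox{and}\quad
\nu\Big(K\setminus\bigcup_{B\in\mathcal B}E_B\Big)<\Delta.\]
\end{prop}

\begin{proof}
Start with \(E=K\). Call a box \(B\) of dyadic shape heavy if
\(\nu(E\cap B)\geq\Delta w(B)^\sigma\). By~\eqref{eq-frost}, a heavy box has width at least
\(\delta\). If there are heavy boxes, choose one, \(B\), of least width, put \(E_B=E\cap RB\),
replace \(E\) by \(E\setminus RB\), and repeat. Each step removes mass at least
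\(\Delta\delta^\sigma\), so the process stops. At that point \(Q\) is not heavy, and so
\(\nu(E)<\Delta\).

When \(B\) is chosen, no narrower box is heavy. Hence \(B\) is rich, with \(\kappa\) a multiple of
\(\nu|_{E\cap B}\). If \(B\) has shape \((h,\phi)\), then \(RB\) is covered by \(C\) boxes of shape
\((h/2,\phi)\), which gives the upper bound for \(\nu(E_B)\). Finally, no box chosen after \(B\) is
contained in \(RB\), so no two chosen boxes are close.
\end{proof}

\section{Measures on visible flags}

We need one measurability result, which is contained in Propositions~3.5 and~3.6 of the arXiv
version of~\cite{oneil}.

\begin{quote}
Let \(\Gamma\) be a continuum, \(Y\) a compact set disjoint from \(\Gamma\), and \(U\) a Borel set.
Then \(\{x\in Y:\dimh(\Gamma_x\cap U)>s\}\) is analytic. On this set there is a universally
measurable map that assigns to \(x\) a non-zero Radon measure, carried by \(\Gamma_x\cap U\), which
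gives mass at most \(Cr^s\) to each disc of radius \(r\).
\end{quote}

The same holds for directions. Indeed, we may move \(\Gamma\) into the upper half-plane, where the
involution \((u,t)\mapsto(u/t,1/t)\) turns upward half-lines of slope \(a\) into segments ending at
\((a,0)\).

We use this involution to give coordinates to viewpoints. The \emph{viewpoint} \((a,b)\) is the
point \((a/b,1/b)\) if \(b>0\), and the upward direction of slope \(a\) if \(b=0\). Let
\[V=\{(a,b):|a|\leq\tfrac14,\ 0\leq b\leq\tfrac1{10}\}.\]
A flag \(f\) is \emph{aimed at} \((a,b)\) if its line passes through this viewpoint, that is, if
\(a=v_f+b\ell_f(0)\). In that case
\begin{equation}\label{eq-aim}
\ell_f(t)=(1-bt)\ell_f(0)+at.
\end{equation}
For any flag \(f\), we define the tube
\[T(f,\rho)=\{(a,b)\in V:|a-v_f-b\ell_f(0)|\leq\rho\}.\]
From now on, constants may depend on \(\Gamma\), the measures and the exponents, unless we say
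otherwise. They never depend on scales, boxes or individual viewpoints.

\begin{prop}\label{prop-setup}
Let \(\Gamma\) be a continuum and \(s>1\). Let \(m_0\) be a Radon measure, on the plane or on the
circle of directions, that gives positive mass to \(X=\{x:\dimh(\Gamma_x)>s\}\). After a similarity
of the plane, there are a non-zero restriction \(m\) of \(m_0\) to a compact set contained in
\(V\), a compact admissible set \(K\subseteq Q\) with \(\pi K\subseteq\Gamma\), and a probability
measure
\[\nu=\int\mu_x\,dm(x)\]
on \(K\), such that \(\mu_x\) is carried by the flags of \(K\) aimed at \(x\), and
\(\mu_x(\pi^{-1}D)\leq Cr^s\) for each square \(D\) of side \(r\).
\end{prop}

\begin{proof}
Consider points first. If \(x\in\Gamma\), then \(\Gamma_x=\{x\}\). So there is
\(x_0\notin\Gamma\) whose neighbourhoods all meet \(X\) in positive measure. For each
\(p\in\Gamma\), take a similarity that sends \(p\) to the origin and \(x_0\) to the point \(u=0\),
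\(t=20\). Finitely many of the preimages of \([-1,1]^2\) cover \(\Gamma\). Let \(Y\) be a closed
disc about \(x_0\), disjoint from \(\Gamma\), that is sent into \(V\) by each of these finitely
many similarities. After applying one of them, \(\dimh(\Gamma_x\cap[-1,1]^2)>s\) for all \(x\) in a
compact subset of \(Y\) of positive measure. Let \(m\) be the restriction of \(m_0\) to this
subset.

Let \(K'\) be the set of flags that, for some \(x\in Y\), are aimed at \(x\) and based in
\(\Gamma_x\cap[-1,1]^2\). Then \(K'\subseteq Q\), and \(K'\) is analytic because
\(\{(x,p):p\in\Gamma_x\}\) is Borel. Lift the measures given by the quoted result to flags aimed at
\(x\), and integrate them with respect to \(m\). We obtain \(\nu\) by restricting to a compact set
\(K\subseteq K'\) of positive measure and multiplying by a constant.

It remains to check that \(K'\) is admissible, and only heights up to \(1\) matter. The rays miss
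\(\Gamma\) at these heights. Suppose that the rays of \(f,g\in K'\), with viewpoints \(x,y\in Y\),
cross at a point \(z\) of height at most \(1\). The boundary of the triangle \(zxy\) misses
\(\Gamma\), and \(\pi f\) lies outside the triangle. Since \(\Gamma\) is connected, it misses the
whole triangle, which contains the part of the wedge up to height \(1\).

For directions, rotate \(x_0\) to the vertical, let \(Y\) be a short arc, and use the wedge itself
in place of the triangle.
\end{proof}

In this setting, a \emph{\(\delta\)-strip} of \(x\) is a set of the form
\[\{f\in K:f\mbox{ is aimed at }x,\ j\delta\leq\ell_f(0)<(j+1)\delta\},\qquad j\in\mathbb Z.\]

\begin{lem}\label{lem-mass}
Let \(0<\delta,\rho\leq1\) and \(\theta>0\).
\begin{enumerate}
\item[(i)] The flags in a \(\delta\)-strip of \(x\) that are not \((\delta,\rho)\)-inner have
\(\mu_x\)-measure at most \(C\delta^s/\rho\).
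\item[(ii)] The \((\delta,\rho)\)-inner flags \(f\) that are based in a given square of side
\(\delta\) and satisfy \(m(T(f,2\rho))\leq\theta\) have \(\nu\)-measure at most
\(C\theta\delta^s\).
\item[(iii)] Suppose that there are Borel sets \(G_\delta\), for all small dyadic \(\delta\), such
that \(\sum_\delta\nu(K\setminus G_\delta)<\infty\) and
\(\nu(G_\delta\cap\pi^{-1}D)\leq C\delta^\alpha\) for each square \(D\) of side \(\delta\). Then
\(\dimh(\Gamma)\geq\alpha\).
\end{enumerate}
\end{lem}

\begin{proof}
(i) By~\eqref{eq-aim}, the lines of a strip are within \(2\delta\) of each other on \([-1,1]\). So
a flag that is not inner has height within \(100\delta/\rho\) of the supremum or the infimum of the
heights in its strip. The base points of such flags are covered by \(C/\rho\) squares of side
\(\delta\).

(ii) We may assume that \(\rho>100\delta\). By Lemma~\ref{lem-three}, we can choose at most two of
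the flags in question so that each of the others, \(g\), has slope within \(\rho\) of that of a
chosen flag \(f\). Then \(|\ell_g(0)-\ell_f(0)|\leq\rho+2\delta\), so every viewpoint in \(V\) at
which \(g\) is aimed belongs to \(T(f,2\rho)\). Thus the viewpoints that contribute have
\(m\)-measure at most \(2\theta\), and each contributes at most \(C\delta^s\).

(iii) If \(\delta_0\) is small, then \(G=\bigcap_{\delta\leq\delta_0}G_\delta\) has positive
measure. Apply the mass distribution principle to the image of \(\nu|_G\) under \(\pi\).
\end{proof}

\section{Proof of Theorem~\ref{thm-exc}}

Since \((d-s)/(s-1)<1\), it is enough to show that
\begin{equation}\label{eq-exc}
d\geq s+\beta(s-1)
\end{equation}
whenever \(0<\beta<1\) and the exceptional set has dimension greater than \(\beta\). By Frostman's
lemma, we may apply Proposition~\ref{prop-setup} with a measure \(m\) that gives mass at most
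\(C_1r^\beta\) to each disc of radius \(r\). Here, and throughout this proof, distances between
viewpoints are measured in the coordinates \((a,b)\).

Fix \(0<\eps<s-1\). For small dyadic \(\delta\), put
\[r=\delta^{s-1-\eps}\quad\mbox{and}\quad\theta=2C_1r^\beta.\]
For dyadic \(\rho\in[\delta,1]\), call a flag \(f\) \emph{\(\rho\)-popular} if
\(m(T(f,4\rho))>\theta\).

Fix \(x=(a,b)\), and suppose that \(M\) of its \(\delta\)-strips contain a \(\rho\)-popular flag.
Choose one such flag \(f\) from each. Each tube \(T(f,4\rho)\) has mass at least \(\theta/2\) at
distance more than \(r\) from \(x\). A viewpoint \(x'=(a',b')\) belongs to this tube only if
\[|(a'-a)-(b'-b)\ell_f(0)|\leq4\rho.\]
This confines \(\ell_f(0)\in[-2,2]\) to an interval of length \(C\rho/|x-x'|\). (That is clear if
\(|b'-b|\geq|x-x'|/10\), and otherwise the inequality forces \(|x-x'|\leq6\rho\).) So \(x'\) lies
in at most \(C\rho/(\delta|x-x'|)\) of the \(M\) tubes, and
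\[\frac{M\theta}2\leq\frac{C\rho}\delta\int_{|x-x'|>r}\frac{dm(x')}{|x-x'|}
\leq\frac{C\rho}\delta\,r^{\beta-1}.\]
Hence \(M\leq C\rho/(\delta r)\). By Lemma~\ref{lem-mass}(i), the flags that are \(\rho\)-popular
but not \((\delta,\rho)\)-inner have \(\nu\)-measure at most \(C\delta^{s-1}/r=C\delta^\eps\).
Remove them from \(K\), for every dyadic \(\rho\in[\delta,1]\), and let \(G_\delta\) be what
remains. Then
\[\nu(K\setminus G_\delta)\leq C\delta^\eps\log(1/\delta).\]

When \(\delta\) is small, every flag of \(K\) is \(1\)-popular, because \(T(f,4)=V\). Given
\(f\in G_\delta\), take the least dyadic \(\rho\geq\delta\) for which \(f\) is \(\rho\)-popular.
Then \(f\) is \((\delta,\rho)\)-inner. In particular \(\rho>100\delta\), and so
\(m(T(f,2\rho))\leq\theta\) by minimality. Lemma~\ref{lem-mass}(ii), summed over \(\rho\), gives
\[\nu(G_\delta\cap\pi^{-1}D)\leq C\delta^{s+\beta(s-1-\eps)}\log(1/\delta)\]
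for each square \(D\) of side \(\delta\). We obtain~\eqref{eq-exc} from Lemma~\ref{lem-mass}(iii)
on letting \(\eps\to0\).\qed

\section{Proof of Theorem~\ref{thm-S}}

\subsection{The upper bound}

Suppose that Proposition~\ref{prop-setup} applies with \(m_0\) equal to area, or to length on the
circle of directions. Then
\begin{equation}\label{eq-tube}
m(T(f,\rho))\leq C\rho\quad\mbox{for all \(f\) and \(\rho\)}.
\end{equation}
Let \(B=B(f;h,\phi)\) have dyadic shape and meet \(Q\). The viewpoints in \(V\) at which its flags
are aimed lie in \(T(f,C\phi)\), and \(\pi B\) is covered by \(C/\phi\) squares of side \(w(B)\).
Hence \(\nu\) satisfies~\eqref{eq-frost} for some \(C_0\).

Write \(S=S(d)\). If (a) fails, then we are in this situation for some \(s\) with \(S<s<d\). Put
\[\lambda=d-S>0\quad\mbox{and}\quad\sigma=1+\tfrac12(s-S)<s.\]
The definition of \(S\) shows that
\begin{equation}\label{eq-defS}
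N(h,\phi)\leq(h\phi)^{-S}\quad\mbox{whenever }\phi>(h\phi)^\lambda.
\end{equation}
Apply Proposition~\ref{prop-cover} with a small dyadic \(\delta\). Call a shape \((h,\phi)\) that
occurs in \(\mathcal B\) \emph{blunt} if \(c_1\phi>\delta^\lambda\). For a blunt shape,
\eqref{eq-count}, \eqref{eq-row} and~\eqref{eq-defS} give
\[n(h,\phi)\frac{h\phi}{7\delta}\leq N(c_1h,c_1\phi)\frac{h\phi}{7\delta}
\leq N(c_1\delta/\phi,c_1\phi)\leq C\delta^{-S}.\]
There are at most \(C\log^2(1/\delta)\) shapes, and \(w(B)^\sigma\leq w(B)\). So the sets \(E_B\)
with \(B\) of blunt shape have total measure at most
\[C\delta^{s-\sigma}\delta^{1-S}\log^2(1/\delta)=C\delta^{(s-S)/2}\log^2(1/\delta).\]

Now fix \(\lambda'\in(0,\lambda)\) with \(s+\lambda'>d\), put \(\rho=\delta^{\lambda'}\), and let
\(G_\delta\) be the set of \((\delta,\rho)\)-inner flags. Let \(B\in\mathcal B\) have a shape that
is not blunt. By~\eqref{eq-tube}, the viewpoints at which flags of \(RB\) are aimed have
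\(m\)-measure at most \(C\delta^\lambda\). At the height of the centre of \(B\), the lines of
\(RB\) pass through an interval of length \(Cw(B)\). So, by~\eqref{eq-aim}, \(RB\) meets at most
\(Cw(B)/\delta\) of the \(\delta\)-strips of any one viewpoint. Lemma~\ref{lem-mass}(i) gives
\[\nu(E_B\setminus G_\delta)\leq C\delta^\lambda\,\frac{w(B)}\delta\,\frac{\delta^s}\rho
\leq C\delta^{\lambda-\lambda'}\delta^{s}\Big(\frac{w(B)}\delta\Big)^\sigma
\leq C\delta^{\lambda-\lambda'}\nu(E_B).\]
Adding these estimates, we find that
\[\nu(K\setminus G_\delta)\leq
C\big(\delta^{s-\sigma}+\delta^{(s-S)/2}\log^2(1/\delta)+\delta^{\lambda-\lambda'}\big),\]
which is summable over dyadic \(\delta\). By~\eqref{eq-tube} and Lemma~\ref{lem-mass}(ii),
\(\nu(G_\delta\cap\pi^{-1}D)\leq C\delta^{s+\lambda'}\) for each square \(D\) of side \(\delta\).
Thus \(\dimh(\Gamma)\geq s+\lambda'>d\), by Lemma~\ref{lem-mass}(iii). This contradiction
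proves~(a).

\subsection{A random continuum and an energy estimate}

We turn to (b). If \(S(d)=1\), a segment will do. Otherwise, fix \(1<s<S(d)\). There is a shape
\((h_0,\phi_0)\), of width \(w_0<1\), for which both \(N(h_0,\phi_0)\) and \(\phi_0w_0^{-d}\)
exceed \(w_0^{-s}\). Iterate a longest chain of this shape many times, map the result into
\(\frac1{10}Q\), and discard some boxes. This gives a chain \(B_1,\ldots,B_N\) in
\(\frac1{10}Q\), of some shape \((h,\phi)\) and width \(w\), with
\begin{equation}\label{eq-N}
3w^{-s}<N\leq\phi w^{-d}.
\end{equation}
Let \((u_j,t_j,v_j)\) be the centre of \(B_j\).

For each finite word \(\bi\) in the letters \(1,\ldots,N\), choose \(\zeta_\bi\) uniformly from
\([-\frac1{10},\frac1{10}]\) and \(\xi_\bi\) uniformly from \([-\frac12,\frac12]\), all
independently. Put
\[Z_\bi(u,t)=(u+\xi_\bi t,\ t+\zeta_\bi),\qquad A_\emptyset=\mathrm{id},\qquad
A_{\bi j}=A_\bi\circ Z_\bi\circ A_{B_j},\]
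and let \(Q_\bi=A_\bi Q\). The boxes \(Z_\bi B_j\) form a chain, and their flags satisfy
\begin{equation}\label{eq-small}
|u|\leq0.06,\qquad|t|\leq0.2,\qquad|v|\leq0.6.
\end{equation}
So the \(Q_{\bi j}\) form a chain inside \(Q_\bi\). An infinite word \(\bi\), with prefixes
\(\bi|n\), determines a flag \(f(\bi)\in\bigcap_nQ_{\bi|n}\). Let \(K\) be the compact set of all
these flags. The set \(\pi K\) is covered by \(C(N/\phi)^n\) squares of side \(w^n\), so
\(\dimh(\pi K)\leq d\).

\begin{lem}\label{lem-connect}
There is a continuum \(\Gamma^0\subseteq[-1,1]^2\) of dimension at most \(d\) that contains
\(\pi K\) and the point \(o=(0,-1)\), and that meets no ray of a flag in \(K\).
\end{lem}

\begin{proof}
It is enough to join \(A_\bi o\) to \(A_{\bi j}o\), for all \(\bi\) and \(j\), by a polygonal path
in \(\pi Q_\bi\) that avoids the rays. For then the union of the paths is connected, and its
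closure is obtained by adding \(\pi K\).

A flag \(f\in K\setminus Q_\bi\) satisfies \(\{f\}\prec Q_\bi\) or \(Q_\bi\prec\{f\}\), so its ray
misses \(\pi Q_\bi\). After normalising, we may therefore assume that \(\bi\) is empty. Write
\(A_jo=(u_0,\tau)\). The rays of \(K\cap Q_j\) lie strictly above height \(\tau\). For
\(-1\leq t\leq\tau\), put
\begin{align*}
L(t)&=\max\big(\{-1\}\cup\{\ell_f(t):f\in K\cap Q_k,\ k<j,\ t_f\leq t\}\big),\\
U(t)&=\min\big(\{1\}\cup\{\ell_g(t):g\in K\cap Q_k,\ k>j,\ t_g\leq t\}\big).
\end{align*}
If \(f\) and \(g\) occur in these formulas, then \(\ell_f<\ell_g\) at \(\max\{t_f,t_g\}\), and
\(\ell_f(\tau)<u_0<\ell_g(\tau)\). Hence \(\ell_f<\ell_g\) at all heights in between. Together
with~\eqref{eq-small}, this shows that \(L<U\), that \(L(\tau)<u_0<U(\tau)\), and that
\(L(-1)<0<U(-1)\). The function \(L\) is upper semicontinuous and \(U\) is lower semicontinuous. So
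a piecewise linear partition of unity gives a piecewise linear function strictly between them,
with the values \(0\) at \(-1\) and \(u_0\) at \(\tau\). Its graph is the required path.
\end{proof}

\begin{lem}\label{lem-energy}
There is \(c_s>0\) such that, for each \(x\in V\), we have \(\dimh(\Gamma^0_x)\geq s\) on an event
of probability at least \(c_s\). This event is jointly measurable in \(x\) and the random choices.
\end{lem}

\begin{proof}
Call a finite word \emph{alive} if \(A_\bj^{-1}x\in V\) for each of its prefixes \(\bj\), itself
included. Suppose that \(\bi\) is alive, and let \(A_\bi^{-1}x=(a,b)\). Put
\(e=1-b\zeta_\bi-bt_j\). Then \(A_{\bi j}^{-1}x\) is the viewpoint
\[\left(\frac{a-bu_j-v_je-\xi_\bi(1-b\zeta_\bi)}{\phi e},\ \frac{hb}e\right).\]
Here \(|u_j|\leq\frac1{100}\) and \(|t_j|,|v_j|,h,\phi\leq\frac1{10}\). It follows that \(\bi j\)
is alive precisely when \(\xi_\bi\) belongs to an interval
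\(J_{\bi j}\subseteq[-\frac12,\frac12]\) of length at least \(\phi/3\). This interval depends only
on the \(\zeta\)'s and on those \(\xi_\bj\) for which \(\bj\) is a proper prefix of \(\bi\). If
\(\bi\) is not alive, put \(J_{\bi j}=[-\frac12,\frac12]\). Define weights by
\[\omega_\emptyset=1,\qquad
\omega_{\bi j}=\omega_\bi\,\frac{\mathbf 1_{J_{\bi j}}(\xi_\bi)}{|J_{\bi j}|},\]
so that \(\omega_\bi>0\) exactly when \(\bi\) is alive. Let \(\Pi\) be the uniform product measure
on infinite words, and let \(\mu_n\) be the image of \(\omega_{\bi|n}\,d\Pi(\bi)\) under
\(\bi\mapsto\pi f(\bi)\). Its total mass \(\|\mu_n\|\) has mean \(1\).

Let \(\bi\) and \(\bj\) be infinite words whose longest common prefix has length \(k\). Bound each
of the first \(k+1\) factors of \(\omega_{\bj|n}\) by \(3/\phi\), and then integrate out the
\(\xi\)'s, starting with the longest words. This gives
\[\E\big(\omega_{\bi|n}\,\omega_{\bj|n}\mid\mbox{all the \(\zeta\)'s}\big)\leq(3/\phi)^{k+1}.\]
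The boxes \(B_j\) are compact and form a chain. So the lines of \(f(\bi)\) and \(f(\bj)\) are at
least \(cw^k\) apart at the greater of the two heights, and hence
\[|\pi f(\bi)-\pi f(\bj)|\geq c\big(w^k+|t_{f(\bi)}-t_{f(\bj)}|\big).\]
The height \(t_{f(\bi)}=\sum_{l\geq0}h^l(\zeta_{\bi|l}+t_{i_{l+1}})\) depends only on the
\(\zeta\)'s. The variable \(\zeta_{\bi|k+1}\) does not occur in \(t_{f(\bj)}\), so the difference
of the two heights has density at most \(5h^{-k-1}\). Since \(s>1\),
\[\E\big(w^k+|t_{f(\bi)}-t_{f(\bj)}|\big)^{-s}\leq Ch^{-k}w^{k(1-s)}=C\phi^kw^{-ks}.\]
These estimates and~\eqref{eq-N} give
\[\E\,I_s(\mu_n)\leq C\sum_{k\geq0}N^{-k}(3/\phi)^k\phi^kw^{-ks}
=C\sum_{k\geq0}\Big(\frac3{Nw^s}\Big)^k\leq C,\]
uniformly in \(n\) and \(x\). In particular, \(\E\|\mu_n\|^2\leq C\).

By the inequalities of Paley--Zygmund and Markov, there are \(c_s>0\) and \(M\) such that each of
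the events \(\{\|\mu_n\|\geq\frac12,\ I_s(\mu_n)\leq M\}\) has probability at least \(c_s\). The
event that infinitely many of them occur has probability at least \(c_s\), and it is jointly
measurable. On this event, a subsequence of \((\mu_n)\) converges weakly to a non-zero measure of
finite \(s\)-energy. The limit is carried by the points \(\pi f(\bi)\) for which all prefixes of
\(\bi\) are alive. For such a word, each \(Q_{\bi|n}\) contains a flag aimed at \(x\). So
\(f(\bi)\) is aimed at \(x\), and \(\pi f(\bi)\in\Gamma^0_x\) by Lemma~\ref{lem-connect}.
\end{proof}

To finish the proof of (b), we attach many independent copies to a segment. Choose a sequence
\((s_n,k_n,\alpha_n,\beta_n)\) in which every element of
\[\big(\mathbb Q\cap(1,S(d))\big)\times\mathbb Q\times\{\pm1\}\times\{\pm1\}\]
occurs infinitely often. Let \(\Gamma^n\) be independent continua constructed as above with
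\(s=s_n\), using the same chain for equal values of \(s_n\). Put
\[\Psi_n(u,t)=\big(\alpha_n(1-2^{-n})+r_n(u+k_n(t+1)),\ \beta_nr_n(t+1)\big),\]
where \(r_n>0\) is so small that \(\Psi_n([-1,1]^2)\) has diameter at most \(4^{-n}\). Then
\[\Gamma=\big([-1,1]\times\{0\}\big)\cup\bigcup_{n\geq1}\Psi_n(\Gamma^n)\]
is a continuum of dimension at most \(d\) contained in \(\Omega=\{|u|+|t|\leq1\}\).

Let \(x\) be a point outside \(\Omega\) and off the horizontal axis, or a direction that is not
horizontal. There is \(\alpha=\pm1\) such that \([x,(\alpha,0)]\) meets \(\Omega\) only at
\((\alpha,0)\). We can then choose \(k\) and \(\beta\) so that \(\Psi_n^{-1}x\in V\) for all large
\(n\) with \((k_n,\alpha_n,\beta_n)=(k,\alpha,\beta)\). For such \(n\), a line of sight from the
\(n\)th copy to \(x\) moves away from the axis, at an angle bounded below, and meets \(\Omega\)
only very near \((\alpha,0)\). A line that meets two different copies near \((\alpha,0)\) is
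almost horizontal. So, when \(n\) is large, the rest of \(\Gamma\) hides none of the points found
in Lemma~\ref{lem-energy}. By independence, \(\dimh(\Gamma_x)\geq S(d)\) almost surely. Fubini's
theorem and (a) now give~(b).

\subsection{Explicit chains}

The inequality in (c) is part of Lemma~\ref{lem-N}. For equality we need chains that nearly attain
the bound \(N(h,\phi)\leq1/(h\phi^2)\). We obtain them from a subdivision that loses only a null
set of lines.

In this subsection we use coordinates \((u,z)\), where \(z=-t\) is \emph{depth}, and we regard
lines as functions \(u=\ell(z)=p+qz\). Thus \(f\prec g\) means that \(\ell_f<\ell_g\) at the
smaller of the depths \(z_f\) and \(z_g\). Let
\[\gamma=\tfrac12(\sqrt5-1)\quad\mbox{and}\quad z_*=1+\gamma=1/\gamma,\]
so that \(\gamma+\gamma^2=1\). Let \(\mathcal R\) be the open convex quadrilateral with vertices
\((0,0)\), \((1,1)\), \((2\gamma,z_*)\), \((1,z_*)\), and let
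\(\mathcal L=\{(p,q):p>0,\ q>0,\ p+q<1\}\). The flags with base point in \(\mathcal R\) and line in
\(\mathcal L\) form a non-empty open set \(F\subseteq2Q\). Define projective maps
\begin{gather*}
T_0(u,z)=(\gamma u,\gamma z),\qquad T_1(u,z)=(\gamma+\gamma^2u,\ \gamma+\gamma z),\\
T_2(u,z)=\left(\gamma+\gamma^2\,\frac{1-\gamma^2u}{1-\gamma^2z},\
\gamma+\frac{\gamma^2}{1-\gamma^2z}\right).
\end{gather*}
They act affinely on lines. Direct calculation gives the following.
\[\begin{array}{c|l|l|c}
i&\mbox{image of the line }(p,q)&\mbox{vertices of }T_i\mathcal L&\mbox{Jacobian }P_i\\ \hline
0&(\gamma p,\ q)&(0,0),\ (\gamma,0),\ (0,1)&\gamma\\
1&(\gamma+\gamma^2p-\gamma^2q,\ \gamma q)&(\gamma,0),\ (1,0),\ (\gamma^3,\gamma)&\gamma^3\\
2&(\gamma^3p+q,\ 1-\gamma^2p-q)&(0,1),\ (\gamma^3,\gamma),\ (1,0)&\gamma^4
\end{array}\]
\[\begin{array}{c|l}
i&\mbox{vertices of }T_i\mathcal R\\ \hline
0&(0,0),\ (\gamma,\gamma),\ (2\gamma^2,1),\ (\gamma,1)\\
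1&(\gamma,\gamma),\ (1,2\gamma),\ (1+\gamma^5,z_*),\ (1,z_*)\\
2&(1,1),\ (1,2\gamma),\ (1+\gamma^4,z_*),\ (2\gamma,z_*)
\end{array}\]
In particular, \(T_iF\subseteq F\) and \(P_0+P_1+P_2=1\).

\begin{lem}\label{lem-golden}
The sets \(T_0F,T_1F,T_2F\) form a chain.
\end{lem}

\begin{proof}
Let \(f\in T_0F\) and \(g\in T_1F\cup T_2F\), so that \(z_g>\gamma\). Let \(u=\psi(z)\) be the
broken line through \((0,0)\), \((\gamma,\gamma)\) and \((1,z_*)\). From the tables,
\(\ell_f<\psi\) at \(\gamma\) and at \(z_f\), and hence between these depths. Also
\(\ell_g>\psi\) at \(0\), \(\gamma\) and \(z_g\), and hence on \([0,z_g]\). The depth
\(\min\{z_f,z_g\}\) belongs to both ranges, so \(f\prec g\).

Now let \(f\in T_1F\) and \(g\in T_2F\), and put \(z=\min\{z_f,z_g\}\). Let \(u=\chi(z)\) be the
broken line through \((\gamma,\gamma)\), \((1,2\gamma)\) and \((1+\gamma^5,z_*)\). From the
tables, \(\ell_f<\chi\) at \(2\gamma\) and \(z_f\), while \(\ell_g>\chi\) at \(\gamma\),
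\(2\gamma\) and \(z_g\). So \(\ell_f(z)<\chi(z)<\ell_g(z)\) if \(z\geq2\gamma\) or \(z=z_f\). In
the remaining case, \(z=z_g<2\gamma\), and then \(\ell_f(z)<\ell_f(2\gamma)<1<u_g=\ell_g(z)\).
\end{proof}

In the range \(0<z<z_*\), each \(T_i\) takes horizontal lines to horizontal lines and preserves
their order. Hence \(T_0\) and \(T_1\) preserve \(\prec\) on \(F\), and \(T_2\) reverses it. For a
word \(\bi=i_1\ldots i_n\), put \(T_\bi=T_{i_1}\circ\cdots\circ T_{i_n}\) and
\(P_\bi=P_{i_1}\cdots P_{i_n}\). By induction, the \(3^n\) sets \(T_\bi F\) can be arranged in a
chain.

We next find a box in each of these sets. The second coordinate of the image of the line \((p,q)\)
under \(T_\bi\) has the form \(\pm\phi_\bi(r_\bi p+q)+\mathrm{constant}\). For the empty word,
\(\phi=1\) and \(r=0\). Appending the letter \(i\) changes \((\phi,r)\) to \((\phi',r')\), where
\[\begin{array}{c|ccc}
i&0&1&2\\ \hline
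\phi'/\phi&1&\gamma(1-\gamma r)&1-r\\
r'&\gamma r&\gamma r/(1-\gamma r)&\gamma^2+\gamma^4r/(1-r)
\end{array}\]
It follows that \(0\leq r_\bi\leq\gamma\) and \(\gamma^{2n}\leq\phi_\bi\leq1\).

The map \(G_r(u,z)=(u,z)/(1-rz)\) acts on lines by \((p,q)\mapsto(p,q+rp)\). So the projective map
\(T_\bi\circ G_{r_\bi}^{-1}\) acts on slopes by \(q\mapsto\pm\phi_\bi q+\mathrm{constant}\). It
therefore preserves parallelism and is affine. It also preserves horizontal lines and their order,
and it has Jacobian \(P_\bi\) on lines. Up to the reflection \(u\mapsto-u\), it is thus equal to
\(A_B\) for a box \(B\) of shape \((h_\bi,\phi_\bi)\), where
\[h_\bi\phi_\bi^2=P_\bi.\]
By compactness, there is \(c>0\) such that each of the open sets \(G_rF\), \(0\leq r\leq\gamma\),
contains a box of shape \((c,c)\). Hence \(T_\bi F\) contains a box of shape
\((ch_\bi,c\phi_\bi)\). In particular, \(h_\bi\leq C\).

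\begin{lem}\label{lem-drift}
There is \(c>0\) such that, for all large \(n\), the words of length \(n\) with
\(\phi_\bi^6\leq P_\bi\) satisfy \(\sum P_\bi\geq c\).
\end{lem}

\begin{proof}
Choose the letters independently, with probabilities \(P_0,P_1,P_2\). Let \(m_1\) and \(m_2\) be
the lower limits of \(\E r_\bi\) and \(\E r_\bi^2\) as \(n\to\infty\). The last table gives
\begin{align*}
\E(r'^2\mid r)&\geq\gamma^8+(\gamma^3+\gamma^5)r^2,\\
\E(r'\mid r)&\geq\gamma^6+(\gamma^2+\gamma^4+\gamma^8)r+(\gamma^5+\gamma^8)r^2,\\
\E(\log(\phi/\phi')\mid r)&\geq\gamma^3\log(1/\gamma)+2\gamma^4r+\tfrac12\gamma^3r^2,
\end{align*}
where we have used \(1/(1-y)\geq1+y\) and \(-\log(1-y)\geq y+y^2/2\). Hence
\[m_2\geq\frac{\gamma^8}{1-\gamma^3-\gamma^5}>0.031,\qquad
m_1\geq\frac{\gamma^6+0.031(\gamma^5+\gamma^8)}{1-\gamma^2-\gamma^4-\gamma^8}>0.131,\]
and
\[\liminf_{n\to\infty}\frac1n\,\E\log(1/\phi_\bi)\geq0.1135+0.0382+0.0036>0.155.\]
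On the other hand,
\[\frac1n\,\E\log(1/P_\bi)=(\gamma+3\gamma^3+4\gamma^4)\log(1/\gamma)<0.92.\]
So \(\log(P_\bi/\phi_\bi^6)\) has mean at least \(n/100\) when \(n\) is large. It never exceeds
\(Cn\), and so it is non-negative with probability at least \(1/(100C)\).
\end{proof}

Sort the words in Lemma~\ref{lem-drift} into at most \(Cn^2\) classes, on each of which
\(h_\bi\) and \(\phi_\bi\) vary by a factor of at most \(2\). One class has
\(\sum P_\bi\geq c/n^2\). Shrink its boxes to a common shape and normalise \(2Q\). Since
\((h_\bi\phi_\bi)^2=h_\bi P_\bi\leq C\gamma^n\), we obtain a shape \((h,\phi)\), of width \(w\),
with
\[w\leq C\gamma^{n/2},\qquad\phi^5\leq Cw,\qquad N(h,\phi)\geq\frac c{n^2w\phi}.\]

Let \(d=1+2\lambda\), where \(0<\lambda\leq\frac15\), and put
\(\delta=\min\{w,\phi^{1/\lambda}\}\). Then \(\delta\) is comparable to \(\phi^{1/\lambda}\), and
\eqref{eq-row} gives \(N(\delta/\phi,\phi)\geq c/(n^2\delta\phi)\). As \(n\to\infty\), the width
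\(\delta\) tends to zero at least exponentially fast. So both terms in the definition of \(S(d)\),
evaluated at the shape \((\delta/\phi,\phi)\), tend to \(1+\lambda=(1+d)/2\). The case \(d=1\) is
contained in Lemma~\ref{lem-N}, and (c) is proved.

\subsection{The gap below \(3/2\)}

Suppose that \(\frac75\leq s<S(2)\). By (b) and the first paragraph of the proof of (a), there is a
probability measure \(\nu\) on a compact admissible set \(K\subseteq Q\) that
satisfies~\eqref{eq-frost}. Choose a box \(B_0\) of dyadic shape for which \(\nu(B_0)/w(B_0)^s\)
is at least half the supremum of such ratios. Restrict \(K\) and \(\nu\) to \(B_0\), normalise
\(B_0\), and rescale the measure to have mass one. In this way we may assume that \(C_0=2\). Take
\(\sigma=\frac65\). All the constants below are then absolute.

For dyadic \(w\), put
\[a(w)=\sum_{h\phi=w}n(h,\phi)\,h^2\phi,\]
so that \(\sum_wa(w)\leq C\) by~\eqref{eq-area}. If \(h\phi=w\), then \eqref{eq-count} and
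Lemma~\ref{lem-N} give
\[n(h,\phi)\leq\min\left\{\frac{a(w)\phi}{w^2},\ \frac C{w\phi}\right\}.\]
Summing over dyadic \(\phi\), we obtain
\[\sum_{h\phi=w}n(h,\phi)\leq Ca(w)^{1/2}w^{-3/2}.\]

If \(\delta\leq2^{-10}\) is dyadic, then \(\Delta=2\delta^{s-\sigma}\leq\frac12\), and
Proposition~\ref{prop-cover} yields
\[\frac12\leq C\delta^{s-\sigma}\sum_{w\geq\delta}a(w)^{1/2}w^{\sigma-3/2}
=C\delta^{s-3/2}\sum_{w\geq\delta}\Big(\frac\delta w\Big)^{3/10}a(w)^{1/2}.\]
By the Cauchy--Schwarz inequality,
\[\delta^{3-2s}\leq C\sum_{w\geq\delta}\Big(\frac\delta w\Big)^{3/10}a(w).\]
We sum this over \(\delta\) to get
\[\sum_{k\geq10}2^{-k(3-2s)}\leq C\sum_wa(w)\leq C.\]
The left side increases to infinity as \(s\) increases to \(3/2\). Hence \(s\) is at most an
absolute constant smaller than \(3/2\). This proves~(d), and completes the proofs of
Theorems~\ref{thm-S} and~\ref{thm-main}.\qed

\end{document}
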